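\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\In}{In}

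\title{Fully Dynamic Reachability and Approximate Distances\\ in Minor-Free Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic oracle for reachability and $(1+\eps)$-approximate distances in weighted digraphs that exclude a fixed minor, and in particular in planar digraphs. For every constant $\delta>0$, it is built in $O(n^{1+\delta})$ time, answers queries in $O(n^\delta)$ time, and processes updates in $O(n^\delta)$ amortized time. An update inserts or deletes an edge, or makes a vertex of arbitrary degree fail or recover. Operations arrive online and no embedding is needed. The oracle is Monte Carlo randomized. The distance guarantee assumes an oblivious adversary, whereas reachability queries allow an adaptive one.

Already for reachability, the previous online bounds were $O(n^{0.664})$ for planar digraphs, $\Ot(\sqrt n)$ with a fixed embedding, and $\Ot(n^{2/3})$ for minor-free digraphs.

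The main obstacle is that planar digraphs do not have small planar emulators. We replace planarity by a local closure property that survives both compression and updates. We show that this property yields short hub labels in which any fixed deletion does little expected damage.
\end{abstract}

\section{Introduction}

A reachability oracle stores a directed graph so that one can quickly tell whether there is a path from a query vertex $u$ to a query vertex $v$. For general sparse digraphs, no oracle combining near-linear size with fast queries is known. Planar digraphs behave much better. Thorup~\cite{Tho04} gave near-optimal oracles for both reachability and $(1+\eps)$-approximate distances, and Holm, Rotenberg and Thorup~\cite{HRT15} obtained an optimal one for reachability.

These oracles describe a graph that never changes. Italiano, Karczmarz and Parotsidis~\cite{IKP21} showed that a planar reachability oracle can tolerate one failed vertex or edge with $O(n\log n)$ space and $O(\log n)$ query time. They also pointed out that fully dynamic oracles can simulate many failures, but are usually too slow to compete. The question behind this line of work is whether planar digraphs admit almost optimal oracles under \emph{arbitrary} changes. We show that they do in the amortized sense, for approximate distances as well as reachability, and that excluding any fixed minor is enough.

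\paragraph{Related work.}
Boneh et al.~\cite{BCGMW25} extended the single-failure result to labeling schemes and approximate distances. Charalampopoulos, Mozes and Tebeka~\cite{CMT19} handle several failures and exact distances, with polynomial trade-offs between space and query time.

For fully dynamic planar reachability, Subramanian~\cite{Sub93} obtained $\Ot(n^{2/3})$ time per operation. Diks and Sankowski~\cite{DS07} obtained $\Ot(\sqrt n)$ when updates respect a fixed embedding. Recently, Karczmarz and W{\l}odarczyk~\cite{KW26} improved the first bound to $O(n^{0.664})$, and achieved $O(n^{0.49})$ in the offline model, where all operations are known in advance. As they report, Dahlgaard asked in 2016 whether $n^{1/2-\Omega(1)}$ time is possible, and their work leaves this open online. For minor-free digraphs, the best bound is $\Ot(n^{2/3})$, due to W{\l}odarczyk~\cite{Wlo26}.

Exact distances in planar digraphs can be maintained in $\Ot(n^{2/3})$ time~\cite{FR06,Kle05}, and in $\Ot(\sqrt n)$ time under offline weight updates~\cite{DPW22}. We know of no faster fully dynamic oracle for approximate directed distances. In \emph{undirected} planar graphs, Abraham, Chechik and Gavoille~\cite{ACG12} maintain $(1+\eps)$-approximate distances in $\Ot(\sqrt n)$ time, and Filtser, Goranci, Patel and Probst Gutenberg~\cite{FGPP24} do so in $n^{o(1)}$ time. The latter result repeatedly compresses the graph into the small planar emulators of~\cite{CKT22}. This route is closed for digraphs, because a planar emulator of the reachability relation on $k$ terminals may need $\Omega(k^2)$ vertices~\cite{KW26}.

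\paragraph{Our results.}
We allow three kinds of \emph{updates}: inserting an edge, deleting an edge, and switching a vertex off or on. Distances are measured in the subgraph induced by the vertices that are on.

\begin{theorem}\label{t:main}
Fix an integer $t$ and a constant $\delta>0$. Let $G$ be a simple $n$-vertex digraph with integer weights in $[1,W]$ that is $K_t$-minor-free at all times. Let $0<\eps<1$, and assume $\eps^{-1},\log W\le\polylog n$. There is a randomized data structure of size $O(n^{1+\delta})$ that supports updates and, given $u$ and $v$, returns a number between $\dist(u,v)$ and $(1+\eps)\dist(u,v)$.

Consider any sequence of polynomially many operations that is revealed online and is independent of the random bits. With high probability, all answers are correct, every query takes $O(n^\delta)$ time, and the preprocessing together with the first $k$ updates takes $O((n+k)n^\delta)$ time for every $k$.
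\end{theorem}

\begin{corollary}
If only reachability queries are asked, the same bounds hold when each operation may depend on the previous answers.
\end{corollary}
\begin{proof}
The sequence that the adversary would produce if it received only correct answers is independent of our random bits. With high probability we answer that sequence correctly, and then it is the sequence actually produced.
\end{proof}

In particular, a query under any set of $f$ failed vertices or edges takes $O((f+1)n^\delta)$ amortized time. The constants are computable from $\delta$, so letting $\delta$ decrease slowly with $n$ gives $n^{o(1)}$ time per operation. They grow very quickly as $\delta\to0$, and we do not obtain polylogarithmic or worst-case update bounds. For a single failure, the oracle of~\cite{IKP21} remains faster.

\paragraph{Overview of the oracle.}
We maintain a constant number of shrinking graphs, each compressing the previous one. This is the hierarchy of vertex sparsifiers of Chen et al.~\cite{CGHPS20}. As in Forster et al.~\cite{FGNS23}, each sparsifier is assembled from hub labels~\cite{CHKZ03}. Three problems have to be solved.

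First, the compressed graphs are not minor-free. Karczmarz and W{\l}odarczyk~\cite{KW26} proposed preserving a weaker property, in their case bounded VC dimension. We preserve a different one. Every arc of a compressed graph stands for a walk in $G$, and the arcs are grouped into small \emph{blocks}. Whenever a few of these walks cross, their blocks contain a path that imitates switching between the walks at the crossings. The algorithm never computes a crossing.

Second, one deletion must not destroy many labels. We put prices on the blocks and build labels out of cheap walks, handling expensive paths by random sampling as in~\cite{UY91}. Following R\"acke's use of multiplicative weights~\cite{Rac08}, we turn this into a distribution over labelings in which every block has small expected load.

Third, multiplicative weights converges quickly only if no single labeling overloads a block by much. A hub serving many vertices must therefore lie in many blocks. Our main structural theorem says that such hubs exist once a few bottlenecks have been removed. This is the only use of the excluded minor. We find the hubs by sampling and by pruned searches in the style of~\cite{AIY13}.

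\paragraph{Organization of the paper.}
Section~\ref{s:prelim} fixes notation and proves a crossing lemma. Section~\ref{s:systems} defines the closure property. Section~\ref{s:dynamic} derives Theorem~\ref{t:main} from a static labeling theorem, Theorem~\ref{t:robust}. That theorem rests on Theorem~\ref{t:cover}, which in turn rests on Theorem~\ref{t:hub}. These three are proved in Sections~\ref{s:robust}, \ref{s:cover} and~\ref{s:hub}.

\section{Preliminaries}\label{s:prelim}

A \emph{path} is a walk without repeated vertices. We write $w(Q)$ for the length of a walk $Q$, and $Q[a,b]$ for the subpath of a path $Q$ from $a$ to $b$. Minors refer to the underlying undirected graph of $G$, including the vertices that are off. We assume that $n$ is sufficiently large.

\emph{With high probability} (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$. We take union bounds over polynomially many such events without comment. Subroutines that exceed their time bounds are stopped. By the Chernoff bound, $O(\theta^{-1}\log n)$ trials distinguish w.h.p.\ an event of probability at least $\theta$ from one of probability at most $\theta/2$.

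\paragraph{Splitting vertices.}
The digraph $\Gh$ has two vertices $v^-,v^+$ for each vertex $v$ of $G$. It has an edge $v^-v^+$ of weight $1$ whenever $v$ is on. For each edge $uv$ of weight $w$ in $G$, it has an edge $u^+v^-$ of weight $2w-1$. If $u$ is on, the distance from $u^+$ to $v^+$ is $2\dist(u,v)$. The graph $\Gh$ has $O(n)$ edges, and each update changes one of them.

The graph $\Gh$ need not be minor-free, but it retains the one property we need. The proof combines the flow method of~\cite{BLR10,Mat14} with the subdivision argument of~\cite{KL24}. A multigraph has \emph{conductance at least $\phi$} if every cut has at least $\phi$ times as many edges as the smaller of the degree sums of its two sides.

\begin{lemma}\label{l:cross}
Let $F$ be a connected loopless multigraph with $k\ge1$ edges and conductance at least $\phi$. Place its vertices at vertices of $\Gh$, not necessarily distinct. Assign to each edge a directed walk in $\Gh$ from the place of one end to the place of the other. Then an $\Omega_t(\phi^2/\log^2(k+1))$ fraction of the $k^2$ ordered pairs of edges have walks with a common vertex.
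\end{lemma}
\begin{proof}
Let $\pi(x)=\deg(x)/2k$, and put demand $\pi(x)\pi(y)$ on each ordered pair $(x,y)$. The demand across any cut is at most $1/(\phi k)$ times its number of edges. Leighton and Rao~\cite{LR99} proved that product demands can be routed with congestion within a logarithmic factor of the largest such ratio. So there is a random $x$--$y$ path for each pair such that, for independent $x,y\sim\pi$, each edge is used with probability at most $\beta=O(\log(k+1)/(\phi k))$.

Add to this path a uniformly random edge at $x$, and call the resulting nonempty edge set a \emph{connection}. The bound $\beta$ changes by only a constant factor. The \emph{image} of a connection is the union of its walks, projected to $G$. It is connected and contains the projected places of $x$ and $y$.

Subdivide each edge of $K_t$ twice. Map the vertices of this graph independently according to $\pi$, and give each edge a random connection between its ends. Suppose that any two edges without a common end get disjoint images. For each original vertex of $K_t$, take the union of the images of its incident edges. These $t$ sets are connected and disjoint. The image of a middle edge meets the two appropriate sets, and avoids the other sets and all other middle images. This gives a $K_t$ minor in $G$, which is impossible.

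Edges without a common end have independent connections. Hence $t^4\beta^2I\ge1$, where $I$ counts the ordered pairs of edges of $F$ whose projected walks intersect.

Let $I'$ count the pairs that intersect in $\Gh$. If two walks are disjoint in $\Gh$ and their projections share $v$, then one ends at $v^-$ and the other starts at $v^+$. Suppose $a_v$ walks end at $v^-$ and $b_v$ walks start at $v^+$. Then $I-I'\le\sum_v2a_vb_v\le\sum_v a_v^2+\sum_vb_v^2\le2I'$, and the lemma follows.
\end{proof}

\section{Closed Systems}\label{s:systems}

\begin{definition}
A \emph{block} of size at most $g$ is a digraph with at most $g$ vertices, all taken from $\Gh$, and at most $g$ arcs. Each arc $uv$ has a nonnegative integer \emph{tier} and a \emph{trace}, which is a nonempty $u\to v$ walk in the current graph $\Gh$. The length of the arc is the length of its trace. A \emph{system} is a collection of blocks.
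\end{definition}

We regard a system $H$ as the union of its blocks, keeping parallel arcs distinct. The tier of a walk in $H$ is the largest tier of its arcs. A walk \emph{uses} a block if it contains one of its arcs. We write $\deg(v)$ for the number of blocks containing $v$. Traces appear only in the analysis and are not stored.

A \emph{point} of a nonempty walk $R$ in $H$ is an occurrence of an arc on $R$, together with an occurrence of a vertex on the trace of that arc. The points of $R$ have a natural order $\preceq$.

A \emph{splice} of walks $R_1,\dots,R_k$, where $k\le5$, is given by points $x_i\preceq y_i$ of each $R_i$. We require that $x_1$ is the first point of $R_1$, that $y_k$ is the last point of $R_k$, and that $y_i$ and $x_{i+1}$ are at the same vertex of $\Gh$. The splice describes the walk in $\Gh$ that follows $R_i$ from $x_i$ to $y_i$ and then \emph{switches} to $R_{i+1}$. Its ends and its length are those of this walk.

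\begin{definition}
A system is \emph{$(p,\eps)$-closed} if, for every $j<p$, every splice of at most five single arcs of tier at most $j$ has a \emph{connector}. A connector is a path of tier at most $j+1$ with the same ends as the splice and at most $1+\eps$ times its length, which uses only the blocks of the spliced arcs.
\end{definition}

Removing blocks preserves this property. The system in which each edge of $\Gh$ forms its own block, with tier $0$, is $(p,0)$-closed for all $p$. The definition extends to longer walks as follows.

\begin{fact}\label{f:splice}
In a $(p,\eps)$-closed system, consider a splice of walks $R_1,\dots,R_k$ of tier at most $j<p$. Cut it wherever it passes from one arc of some $R_i$ to the next arc of $R_i$. Each part is either a whole arc or a splice of arcs that contains a switch. Replace the at most four parts of the second kind by their connectors. The result is a walk of tier at most $j+1$ with the same ends and at most $1+\eps$ times the length. It uses only blocks used by $R_1,\dots,R_k$.
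\end{fact}

\paragraph{Conventions on parameters.}
Systems have at most $N$ blocks of size at most $g$, and $h\ge2$ is a compression parameter. The numbers $N,g,h,\eps^{-1}$ are at most $n^2$, and the parameters $\rho,\Lambda,M$ used later are polynomial in $n$. Arc lengths are at most $2^{\log^2(nW)}$.

Each statement involving $c$ and $\gamma$ asserts that \emph{for every $\eta\in(0,1)$ there is an integer $c\ge2$} for which it holds whenever $\eps\le1/c$, with
\[
\gamma=n^{\eta}\,\bigl(g\,\eps^{-1}\log(nW)\bigr)^{c}.
\]
Inside proofs, $\gamma$ denotes any quantity of this form. A fixed power of $\gamma$ is absorbed by starting with a smaller $\eta$. In contrast, $\poly(\cdot)$ always has an \emph{absolute} degree, independent of $\eta$. We can afford a factor $\poly(h)$ in the running time. We can afford only a factor $\gamma$ in quantities that multiply from one level to the next.

\section{Distances Under Updates}\label{s:dynamic}

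The following static theorem is the core of the oracle.

\begin{theorem}\label{t:robust}
Let $H$ be $(p,\eps)$-closed and let $j+c\le p$. In $N\poly(h)\gamma$ time one can sample
\begin{itemize}[itemsep=0pt]
\item for each vertex $v$, sets $\Out(v)$ and $\In(v)$ of at most $\gamma$ \emph{label walks} of tier at most $j+c$, which start and end at $v$, respectively;
\item a set $X$ of blocks with $\E|X|\le\gamma N/h$;
\item for each block $\Pi$, a set of blocks $\dep(\Pi)\ni\Pi$ with $\E|\dep(\Pi)|\le\gamma$.
\end{itemize}
For any fixed nonempty $u\to v$ path $Q$ of tier at most $j$, the following holds w.h.p. Either $Q$ uses a block of $X$, or there are $A\in\Out(u)$ and $B\in\In(v)$ such that $AB$ is a walk, $w(AB)\le(1+c\eps)w(Q)$, and $Q$ uses a block of $\dep(\Pi)$ for every block $\Pi$ used by $AB$.
\end{theorem}

Thus, when $\Pi$ is deleted, it suffices to pass the few blocks of $\dep(\Pi)$ to the next level. Paths that avoid them are still served by intact labels.

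\begin{lemma}\label{l:level}
Fix $p'\ge0$, on which $c$ may depend, and let $h\le N$. Suppose that each update of $G$ inserts and deletes some blocks of a system $H$, which is $(c,\eps)$-closed initially and after each update. Suppose that this evolution is independent of our random bits. Then w.h.p.\ we can maintain a $(p',c\eps)$-closed system $H'$ of at most $\gamma N/h$ blocks of size at most $\gamma$, with the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Initialization and the first $k$ block changes in $H$ take $(k+N)\poly(h)\gamma$ time and cause at most $\gamma(k+N)$ block changes in $H'$.
\item Given a vertex set $T$, we can list in $\gamma|T|$ time a set $J$ of arcs with traces in the current $\Gh$, such that for all $u,v\in T$ the distance using $J$ and the tier-$0$ arcs of $H'$ is at most $1+c\eps$ times the distance using the tier-$0$ arcs of $H$.
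\end{enumerate}
\end{lemma}
\begin{proof}
We use Theorem~\ref{t:robust} with $\eta$ small enough to absorb the powers $\gamma^{O(p'+1)}$ below. Let $c_0$ be its constant, put $\tau_j=j(c_0+1)$, and take $c\ge\tau_{p'+1}$.

\emph{The construction.} We work in phases. Let $H^\circ$ be the system at the start of a phase. For each $j=0,\dots,p'$, sample an independent labeling $\cL_j$ of $H^\circ$ for paths of tier at most $\tau_j$. Denote its sets by $X^\circ_j$ and $\dep_j(\Pi)$. Let $X_{p'+1}$ consist of the blocks of $H^\circ$ deleted so far, and maintain
\[
X_j=X_j^\circ\cup\bigcup_{\Pi\in X_{j+1}}\dep_j(\Pi),\qquad j=p',\dots,0 .
\]
Then $X_0\supseteq\dots\supseteq X_{p'+1}$. A label walk of $\cL_j$ is \emph{live} if it uses no block of $X_{j+1}$. Live walks exist in the current $H$. Theorem~\ref{t:robust} gives the following.
\begin{itemize}
\item[$(*)$] Let $Q$ be a nonempty $u\to v$ path of tier at most $\tau_j$ in $H^\circ$, chosen independently of $\cL_j$. W.h.p., whenever $Q$ uses no block of $X_j$, there are live walks of $\cL_j$ in $\Out(u)$ and $\In(v)$ whose concatenation has length at most $(1+c_0\eps)w(Q)$.
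\end{itemize}

A block of the current $H$ is \emph{exposed} if it lies in $X_0$ or was inserted during the phase. For each exposed block $\Pi$, the system $H'$ has one block with \emph{core} $\Pi$, built as follows. Start with the vertices of $\Pi$. Copy each arc of $\Pi$ of tier at most $\tau_{p'}$, giving it as its new tier the least $j$ for which its old tier is at most $\tau_j$. Then perform stages $j=0,\dots,p'$. In stage $j$, for each vertex present at the start of the stage, add an arc of tier $j$, with its endpoints, for each of its nonempty live label walks in $\cL_j$. The trace of this arc is the concatenation of the traces along the walk. The resulting block has size at most $\gamma$.

\emph{Closure.} Consider a splice of at most five arcs of $H'$ of tier at most $j<p'$. Each arc represents a walk in $H$ of tier at most $\tau_j+c_0=\tau_{j+1}-1$. This walk is either one arc of the corresponding core, or a live label walk, which uses only blocks of $H^\circ\setminus X_{j+1}$. Among the paths of tier at most $\tau_{j+1}$ that join the ends of the splice and use only the blocks used by these walks, let $Q$ be a shortest one, breaking ties in a fixed way. By Fact~\ref{f:splice}, it is at most $1+\eps$ times as long as the splice.

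The path $Q$ is determined by at most five arcs of $H$ or label walks of $\cL_0,\dots,\cL_j$. So it belongs to a polynomial-size family that is independent of $\cL_{j+1}$, and $(*)$ applies to all its subpaths.

Remove from $Q$ the arcs of the cores of the spliced blocks. These arcs have copies of tier at most $j+1$. Each remaining subpath uses only blocks of $H^\circ\setminus X_{j+1}$. Each of its ends is a core vertex or an end of the splice, so it was present in one of the spliced blocks before stage $j+1$. By $(*)$, the subpath can be replaced by at most two arcs added to these blocks in stage $j+1$. We obtain a connector with stretch $(1+\eps)(1+c_0\eps)\le1+c\eps$.

\emph{Property (b).} Let $J$ represent the nonempty live walks of $\cL_0$ that belong to vertices of $T$. Take a fixed shortest tier-$0$ path from $u$ to $v$ in $H$. Its arcs in exposed blocks have copies of tier $0$ in $H'$. The remaining subpaths avoid $X_0$, and their ends lie in $T$ or in exposed blocks. Apply $(*)$ to each of them.

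\emph{Size and property (a).} A phase is \emph{completed} after the update that brings its number of block changes above $N/h$. Consider the moment just before that update, or the end of the sequence if there is none. The set $X_{p'+1}$ at that moment is independent of the labelings and has size at most $N/h$. Moreover, $X_{j+1}$ is independent of $\cL_j$. Thus $\E|X_j|\le\gamma N/h+\gamma\,\E|X_{j+1}|$, and so $\E|X_0|\le\gamma N/h$.

We \emph{abort} the phase and start a new one as soon as $|X_0|$ exceeds twice this bound. Since $X_0$ only grows, a phase is aborted with probability at most $1/2$, conditioned on the past. W.h.p.\ there are therefore $O((1+kh/N)\log n)$ phases.

In one phase, at most $\gamma N/h$ blocks are ever exposed. We replace a block of $H'$ whenever one of its label walks ceases to be live. It only shrinks, so this happens at most $\gamma$ times. Hence a phase causes at most $\gamma N/h$ changes in $H'$, including the removal of all blocks at its end. Each block of $H^\circ$ enters each $X_j$ at most once, and we then scan its dependency set and the label walks that use it. So a phase takes $N\poly(h)\gamma$ time.
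\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Assume $\delta<1$. Let $C_0\ge2$ bound the degree of $\poly(h)$ in Lemma~\ref{l:level}. Put $h=\lceil n^{\delta/(2C_0)}\rceil$, and let $L=O(1/\delta)$ be the largest integer with $h^L\le n$. Let $H_0$ be the system of single edges of $\Gh$. For $i=1,\dots,L$, maintain $H_i$ from $H_{i-1}$ by Lemma~\ref{l:level}, using fresh random bits. Changes travel only upwards, so the independence assumption holds.

We choose the parameters from the top down. Set $\eta_L=\delta/16$, $p_L=0$ and $\eps_L=\eps/4$. Let $c_i$ be the constant of the lemma for $\eta_i$ and $p'=p_i$, and set
\[
p_{i-1}=c_i,\qquad \eps_{i-1}=\eps_i/c_i,\qquad \eta_{i-1}=\eta_i/(2c_i).
\]
Then $H_i$ is $(p_i,\eps_i)$-closed. Let $\gamma_i$ be the value of $\gamma$ at level $i$, which also bounds the block size of $H_i$, and let $\gamma_0=2$. We have $\gamma_i\le n^{\eta_i}\gamma_{i-1}^{c_i}\polylog n$. By induction $\gamma_i=\Ot(n^{2\eta_i})$, and hence $\prod_i\gamma_i=\Ot(n^{\delta/4})$. For $H_i$ we use the bound $N_i=\Theta(n)\gamma_1\cdots\gamma_i/h^i$ on the number of blocks. Each level multiplies arc lengths by at most a polynomial in $n$, so the conventions of Section~\ref{s:systems} are met.

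By (a), preprocessing and $k$ updates take $\Ot((n+k)n^{\delta/4}h^{C_0})=O((n+k)n^\delta)$ time. The space at each level is bounded by the time of one phase, and is $O(n^{1+\delta})$.

For a query $(u,v)$ with $u$ on, let $T_0=\{u^+,v^+\}$. For $i=1,\dots,L$, apply (b) to $T_{i-1}$ to obtain $J_i$, and let $T_i$ consist of $T_{i-1}$ and the endpoints of $J_i$. Let $d_i$ be the distance from $u^+$ to $v^+$ using $J_1\cup\dots\cup J_i$ and the tier-$0$ arcs of $H_i$. In a path attaining $d_{i-1}$, each maximal subpath in $H_{i-1}$ has its ends in $T_{i-1}$. So $d_i\le(1+\eps_i)d_{i-1}$. All arcs have traces in $\Gh$, and hence $d_0\le d_L\le(1+\eps)d_0$.

We return $d_L/2$, computed by Dijkstra's algorithm. The graph it searches has $\Ot(hn^{\delta/2})$ arcs, so this takes $O(n^\delta)$ time.
\end{proof}

\paragraph{Overview of the labeling of Theorem~\ref{t:robust}.}
Give each block a positive integer \emph{price} $\ell(\Pi)$. Each arc has the price of its block, and $\ell(Q)$ is the total price of the arcs of $Q$. We will combine several labelings, each serving the walks up to a given price.

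Such a labeling consists of \emph{entries}. An entry has an \emph{owner} $v$, a \emph{hub} $y$, and a nonempty list of walks. These go from $v$ to $y$ in an \emph{out-entry}, and from $y$ to $v$ in an \emph{in-entry}. Conditions (iii) and (iv) below will bound the number of iterations of multiplicative weights.

\begin{theorem}\label{t:cover}
Let $H$ be $(p,\eps)$-closed with prices $\ell$, let $j+c\le p$ and $\rho\ge1$, and let $H^*\subseteq H$ be a subsystem. Degrees refer to $H$. In $N\poly(h\rho)\gamma$ time one can compute w.h.p.\ a set $X$ of at most $N/h$ blocks and a set of entries with the following properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Each vertex owns at most $\gamma$ entries. Every listed walk lies in $H^*$, has tier at most $j+c$, and has price at most $100g\rho/\eps$.
\item For each $a\to b$ walk $Q$ in $H^*\setminus X$ of tier at most $j$ and price at most $\rho$, there are an out-entry of $a$ and an in-entry of $b$ with the same hub, such that any walk of the first followed by any walk of the second has length at most $(1+c\eps)w(Q)$.
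\item For each $y$, the degrees of the owners, summed over the entries with hub $y$, total at most $\poly(h\rho)\gamma\deg(y)$.
\item For each block $\Pi$, the sum over all entries of the degree of the owner times the fraction of the listed walks that use $\Pi$ is at most $\poly(h\rho)\gamma$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem~\ref{t:robust}}\label{s:robust}

We first describe a random labeling for arbitrary prices with $\sum_\Pi\ell(\Pi)\le2N$. We then choose the prices.

\subsection{The labeling for fixed prices}

Let $K=\lceil n^\eta\rceil\cdot\lceil400g/\eps\rceil$, and let $s=O(1/\eta)$ be the least integer with $K^s\ge h$. Use Theorem~\ref{t:cover} with $\eta^2$ in place of $\eta$. Let $c_1$ be its constant and $\lambda$ its bound on the number of entries per vertex. Then $\lambda^s\le\gamma$.

For the \emph{scales} $r=s-1,\dots,0$, in this order, apply that theorem with tier $j+rc_1$ and price bound $\rho_r=2K^{r+1}$ to the subsystem $H\setminus(X_{r+1}\cup\dots\cup X_{s-1})$. Let $X_r$ be the set it returns. A walk listed at scale $r-1$ then has tier at most $j+rc_1$, has price at most $K^{r+1}/2$, and uses no block of $X_r\cup\dots\cup X_{s-1}$. So it can be part of a walk served at scale $r$.

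Choose one walk uniformly from the list of each entry. Let $\Out(v)$ consist of all concatenations $v=u_0\to u_1\to\dots\to u_r$ with $1\le r\le s$, where $u_i\to u_{i+1}$ is the chosen walk of a scale-$i$ out-entry of $u_i$. Define $\In(v)$ symmetrically. These sets have size at most $\gamma$.

Each block draws an independent uniform number in $[0,1]$. It belongs to $S_r$ if this number is at most
\[
p_r(\Pi)=\min\{1,\;Cg\,\ell(\Pi)\log n/K^r\},
\]
where $C$ is a large constant. Thus $S_0\supseteq\dots\supseteq S_s$, and $S_0$ contains all blocks. Let $X=S_s\cup X_0\cup\dots\cup X_{s-1}$. Then $\E|X|\le\gamma N/h$.

Let $Z_0(\Pi')$ be the vertex set of $\Pi'$. For $r\ge1$, let $Z_r(\Pi')$ be the set of hubs of the scale-$(r-1)$ entries owned by vertices of $\Pi'$. The set $\dep(\Pi)$ consists of $\Pi$ and, for each $r<s$, all $\Pi'\in S_r$ such that some vertex of $Z_r(\Pi')$ owns a scale-$r$ entry whose chosen walk uses $\Pi$.

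\begin{lemma}
This labeling satisfies the guarantee of Theorem~\ref{t:robust} for any fixed path $Q$.
\end{lemma}
\begin{proof}
A path has at most $g$ arcs in any one block. Hence, w.h.p., for each $r$ every subpath of $Q$ that uses no block of $S_r$ has price below $K^r$. Assume this, and assume that $Q$ uses no block of $X$. Let $r^*<s$ be the largest index for which $Q$ uses a block of $S_{r^*}$. For $r\le r^*$, let $a_r$ be the tail of the first arc of $Q$ in a block of $S_r$, and let $b_r$ be the head of the last such arc. Put $\alpha=1+c_1\eps$.

We construct a vertex $u_r$, a walk $F_r$ from $u$ to $u_r$, and a walk $A_r$ from $u_r$ to $a_r$, with
\[
w(F_r)+w(A_r)\le\alpha^r\,w(Q[u,a_r]).
\]
Start with $u_0=u=a_0$ and empty walks. For $r<r^*$, the subpath $Q[a_r,a_{r+1}]$ has price below $K^{r+1}$. So Theorem~\ref{t:cover}(ii) applies at scale $r$ to $A_rQ[a_r,a_{r+1}]$. Let $u_{r+1}$ be the resulting hub. Obtain $F_{r+1}$ by appending to $F_r$ the chosen walk of the out-entry of $u_r$. Let $A_{r+1}$ be the chosen walk of the in-entry of $a_{r+1}$. The inequality is preserved. Symmetrically, construct $v_r$, a walk $B_r$ from $b_r$ to $v_r$, and a walk $F_r'$ from $v_r$ to $v$.

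Since $\ell(Q)<K^{r^*+1}$, the walk $A_{r^*}Q[a_{r^*},b_{r^*}]B_{r^*}$ has price at most $\rho_{r^*}$. It is therefore served by an out-entry of $u_{r^*}$ and an in-entry of $v_{r^*}$. Extending $F_{r^*}$ and $F'_{r^*}$ by their chosen walks gives $A\in\Out(u)$ and $B\in\In(v)$ with $w(AB)\le\alpha^sw(Q)\le(1+c\eps)w(Q)$.

The scale-$r$ entry on $A$ is owned by $u_r$. This vertex lies in $Z_r(\Pi')$, where $\Pi'\in S_r$ is the block of the arc of $Q$ leaving $a_r$. So $\Pi'\in\dep(\Pi)$ for every block $\Pi$ used by the chosen walk of this entry. The same argument applies to $B$.
\end{proof}

\subsection{Choosing the prices}

It remains to bound $\E|\dep(\Pi)|$. For an entry $e$, let $f_e(\Pi)$ be the fraction of its listed walks that use $\Pi$. Define
\[
\load(\Pi)=\sum_{r<s}\ \sum_{\Pi'}p_r(\Pi')\sum_{\substack{e\text{ of scale }r\\ \text{with owner in }Z_r(\Pi')}}f_e(\Pi).
\]
Given the lists, $\E|\dep(\Pi)|\le1+\load(\Pi)$, and the loads can be computed exactly.

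By Theorem~\ref{t:cover}(iii), a vertex $z$ lies in $Z_r(\Pi')$ for at most $\poly(h)\gamma\deg(z)$ blocks $\Pi'$. Together with (iv), this bounds every load by an integer $\omega=\poly(h)\gamma$. The price-weighted average is much smaller. Since $|Z_r(\Pi')|\le g\lambda$,
\begin{equation}\label{e:avg}
\sum_\Pi\ell(\Pi)\load(\Pi)\le\sum_{r<s}\frac{2CgN\log n}{K^r}\cdot g\lambda^2\cdot\frac{200gK^{r+1}}{\eps}\le\gamma N.
\end{equation}

Start with weights $x(\Pi)=1$ and perform $\omega$ iterations. In each iteration, set
\[
\ell(\Pi)=\Bigl\lceil N x(\Pi)\Big/\sum_{\Pi'}x(\Pi')\Bigr\rceil,
\]
compute the lists and loads for these prices, and multiply each $x(\Pi)$ by $1+\load(\Pi)/\omega$.

The prices sum to at most $2N$. By~\eqref{e:avg}, an iteration multiplies the total weight by at most $1+\gamma/\omega$. So the final total is at most $Ne^\gamma$. Since $1+z\ge2^z$ for $z\in[0,1]$, the final weight of $\Pi$ is at least $2$ raised to its average load over the iterations. This average is therefore at most $\log_2N+2\gamma$.

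We pick a uniformly random iteration and sample the labeling from its lists. Then $\E|\dep(\Pi)|\le\gamma$ for every $\Pi$. Failures of Theorem~\ref{t:cover} contribute negligibly to the expectations, because all the sets have at most $N$ elements. The total time is $N\poly(h)\gamma$. This proves Theorem~\ref{t:robust}.

\section{Proof of Theorem~\ref{t:cover}}\label{s:cover}

\subsection{Costs and masses}

We merge length and price into one quantity. A system has \emph{$\Lambda$-costs} if each arc $e$ has a cost that is a positive multiple of $1/\Lambda$, and for some $D>0$ all arcs satisfy
\begin{equation}\label{e:cost}
w(e)/D\le\cost(e)\le w(e)/D+\eps/(20g).
\end{equation}
A walk of cost at most $2$ has at most $2\Lambda$ arcs. A walk \emph{touches} a vertex if it uses a block containing that vertex.

The next theorem, proved in Section~\ref{s:hub}, supplies the hubs. In its application, the light vertices are those of small degree.

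\begin{theorem}\label{t:hub}
There is an integer $\Gamma=\poly(g\eps^{-1}\log n)$, with $\Gamma\ge g\log n$, for which the following holds. Consider a $(p,\eps)$-closed system with $\Lambda$-costs, where $\eps\le1/5$. Let $j<p$ and $q=\Gamma\Lambda$. Let $A$ and $B$ be disjoint sets of polynomially many \emph{tokens}, each placed at a vertex. Let $U\subseteq A\times B$ contain at least $m>0$ pairs, and put $m^*=m^2/(|A||B|)$. Assume that
\begin{itemize}[itemsep=0pt]
\item each $(a,b)\in U$ has a budget $d(a,b)\le2$ and $q$ \emph{routes}, indexed $1,\dots,q$, which are nonempty $a\to b$ paths of tier at most $j$ and cost at most $d(a,b)$;
\item some vertices are declared \emph{light}, and for each light vertex there is at most one index $i$ such that more than $m^*/q$ routes of index $i$ touch it.
\end{itemize}
Then there is a vertex $y$, not light, such that for at least $m^*/\Gamma$ pairs $(a,b)\in U$ some $a\to b$ walk through $y$ has tier at most $j+1$ and cost at most $d(a,b)+10\eps$.
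\end{theorem}

We use it to prove a version of Theorem~\ref{t:cover} with additive error, in which labels are small on average.

\begin{lemma}\label{l:avg}
Let $H$, $H^*$ and $j$ be as in Theorem~\ref{t:cover}, and let $H^*$ have $\Lambda$-costs. Give the vertices of $H$ integer \emph{masses} $\mu(v)\ge\deg(v)$ with total $M$. In $M\poly(h\Lambda)\gamma$ time one can compute w.h.p.\ a set $X$ of at most $M/h$ blocks and a set of entries. An entry owned by $v$ has a \emph{value} at most $2$, and lists $\mu(v)$ walks in $H^*$ of tier at most $j+c$ and cost at most this value. Moreover:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item The masses of the owners, summed over all entries, total at most $\gamma M$.
\item For each $a\to b$ walk $Q$ in $H^*\setminus X$ of tier at most $j$ and cost at most $1$, some out-entry of $a$ and in-entry of $b$ have the same hub and total value at most $\cost(Q)+c\eps$.
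\item The degrees of the owners, summed over the entries with hub $y$, total at most $\poly(h\Lambda)\gamma\deg(y)$.
\item Each block is used by at most $\poly(h\Lambda)\gamma$ listed walks.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:cover}, assuming Lemma~\ref{l:avg}]
Ignore the blocks of price above $\rho$, and put $\Lambda=\lceil40g\rho/\eps\rceil$. For each of the $O(\log^2(nW))$ relevant powers of two $D$, define
\[
\cost(e)=\bigl(\lceil\Lambda w(e)/D\rceil+\ell(e)\bigr)/\Lambda.
\]
These are $\Lambda$-costs. A walk of cost at most $2$ has price at most $2\Lambda\le100g\rho/\eps$.

For each $D$, run Lemma~\ref{l:avg} $s=\lceil11/\eta\rceil$ times, starting with $\mu=\deg$. Let $K=\lceil n^\eta\rceil$. A vertex \emph{fails} in a run if it owns more than $K\gamma$ entries, with $\gamma$ as in part (i) of the lemma. We then discard its entries from that run and multiply its mass by $K$. The failing vertices have mass at most $M/K$, so the total mass at most doubles.

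A vertex that fails $f$ times thus satisfies $K^f\le2^sgN\le n^5$, which gives $f<s/2$. Hence for any two vertices there is a run in which neither fails. We output all the surviving entries and the union of the sets $X$. Multiplying $h$ in the calls by $O(2^ss\,g\log^2(nW))$ ensures that this union has at most $N/h$ blocks. We also give each vertex an out-entry and an in-entry consisting of the empty walk; these serve empty walks $Q$.

Properties (i), (iii) and (iv) of the theorem follow, the last because $\mu\ge\deg$. For (ii), choose $D$ with $D/4<w(Q)\le D/2$. Then $\cost(Q)\le w(Q)/D+2\rho/\Lambda\le w(Q)/D+\eps\le1$. A run in which neither end of $Q$ fails provides walks of total length at most $w(Q)+(c+1)\eps D\le(1+4(c+1)\eps)w(Q)$.
\end{proof}

The rest of this section proves Lemma~\ref{l:avg}.

\subsection{Rounds and uncovered pairs}

Let $K=\lceil n^\eta\rceil$ and $\Delta_k=M/K^k$. Let $R=O(1/\eta)$ be the least positive integer with $\Delta_R\le1$. Put $\Theta=(h\Lambda K\Gamma)^6$. For $0\le k\le R$ define
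\[
j_k=j+R-k,\qquad e_k=10\cdot2^k\eps,\qquad E_k=e_k-10\eps,\qquad r_k=2-2e_k.
\]
Then $E_{k+1}=E_k+e_k$ and $r_k+e_k=r_{k-1}$. Taking $c$ large ensures that $j_0\le p$ and $r_R\ge1$.

The algorithm runs rounds $k=1,\dots,R$. It starts with $H^*$ and deletes blocks as it proceeds; the deleted blocks form $X$. To \emph{isolate} a vertex is to delete all the blocks containing it.

In round $k$, a vertex is \emph{heavy} if its degree in $H$ is at least $\Delta_k/\Theta$, and \emph{light} otherwise. There are at most $M\Theta/\Delta_k$ heavy vertices. For each heavy $y$, the round computes values $d^-_{k,y}(v)$ and $d^+_{k,y}(v)$, possibly infinite, for going from $v$ to $y$ and from $y$ to $v$. It then \emph{selects} some of the heavy vertices as hubs.

Let $\est_k(a,b)$ be the minimum of $d^-_{i,y}(a)+d^+_{i,y}(b)$ over all $i\le k$ and all $y$ selected so far in round $i$. In particular, $\est_0=\infty$. An $a\to b$ walk $Q$ is \emph{$k$-covered} if $\est_k(a,b)\le\cost(Q)+e_k$. Let $\dist_k$ be the least cost of a path of tier at most $j_k$ in the current system, and define
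\[
U_k=\{(a,b):\ a\ne b,\ \dist_k(a,b)\le r_k,\ \est_k(a,b)>\dist_k(a,b)+e_k\}.
\]
We have $U_k\subseteq U_{k-1}$. Deleting blocks or selecting hubs can only shrink $U_k$. The \emph{row} of $a$ is $\{b:(a,b)\in U_k\}$, and \emph{columns} are defined symmetrically. We maintain the following invariant, which is trivial for $k=0$.
\begin{itemize}
\item[$(I_k)$] After round $k<R$, every row and every column of $U_k$ has mass at most $\Delta_k$.
\end{itemize}

Each round starts with a routing step. In rounds $k<R$, a thinning step then establishes $(I_k)$. In round $R$ every vertex is heavy, and we select all of them. Below we describe round $k$ and write $\Delta=\Delta_k$.

\subsection{The routing step}

A walk from $y$ in the current system is \emph{open} if it has tier at most $j_{k-1}$ and cost at most $r_{k-1}$, and none of its prefixes ending at a vertex other than $y$ is $(k-1)$-covered. Open walks to $y$ are defined symmetrically, using suffixes. If an open walk from $y$ ends at $v\ne y$, then $(y,v)\in U_{k-1}$. By $(I_{k-1})$, these vertices $v$ have total mass at most $K\Delta$.

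Process the heavy vertices $y$ one at a time. For each such $v$, repeat the following $\mu(v)$ times: record a cheapest open walk from $y$ to $v$, if one still exists. Do the same for open walks to $y$. Delete a block as soon as it is used by $\Theta^2$ walks recorded in this round.

To implement this, build the acyclic graph of states (vertex, cost) reached by open walks from $y$. It has $O(\Lambda g(\deg(y)+K\Delta))$ arcs. When a block is deleted, remove its arcs, and then repeatedly remove states other than $(y,0)$ that have no incoming arc. A walk is recovered by following surviving arcs backwards.

Let $H_k$ be the system left after all heavy vertices have been processed. Define $d^+_{k,y}(v)$ and $d^-_{k,y}(v)$ to be the least costs of open walks \emph{in $H_k$}. If such a value is finite, then all $\mu(v)$ corresponding walks were recorded, and none costs more than the value. For $v=y$ we use empty walks. If $y$ is selected, each finite value becomes an entry with owner $v$, hub $y$ and these walks as its list.

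The vertices with finite $d^-_{k,y}$ and those with finite $d^+_{k,y}$ form the two \emph{balls} of $y$. To finish the step, isolate every vertex lying in more than $\Theta^2$ balls of other vertices. Estimates between non-isolated vertices can then be evaluated in $\poly(\Theta)$ time. The whole step takes $M\poly(\Theta)$ time.

\begin{lemma}\label{l:prune}
Let $Q$ be an $a\to b$ walk in $H_k$, where $H_0=H^*$.
\begin{enumerate}[itemsep=0pt]
\item[$(A_k)$] Let $k\ge1$. Suppose that $Q$ has tier at most $j_{k-1}$, has cost at most $r_{k-1}$, and visits a vertex $y$ that is heavy in round $k$. Then $d^-_{k,y}(a)+d^+_{k,y}(b)\le\cost(Q)$ or $\est_{k-1}(a,b)\le\cost(Q)+E_k$.
\item[$(B_k)$] Let $k<R$. Suppose that $Q$ has tier at most $j_k$, has cost at most $r_k$, and has a $k$-covered subwalk. Then $\est_k(a,b)\le\cost(Q)+E_{k+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction; $(B_0)$ is vacuous. For $(A_k)$, if $Q$ has no $(k-1)$-covered subwalk, then its parts before and after $y$ are open, and the first alternative holds. Otherwise $(B_{k-1})$ gives the second.

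For $(B_k)$, suppose the estimate for the covered subwalk is attained by a hub $y$ selected in round $i\le k$. Replace the subwalk by the two open walks in $H_i$ that define this estimate. The new walk lies in $H_i$, visits $y$, and has tier at most $j_{i-1}$. Its cost is at most $\cost(Q)+e_k\le r_{i-1}$. Either alternative of $(A_i)$ now gives $\est_k(a,b)\le\cost(Q)+e_k+E_i\le\cost(Q)+E_{k+1}$.
\end{proof}

Applying $(A_R)$ with $y=a$ proves part (ii) of Lemma~\ref{l:avg}.

\begin{lemma}\label{l:list}
At any time after the routing step of round $k$, a row or column of $U_k$ can be listed in $\Delta\poly(\Theta)$ time, together with a path attaining $\dist_k$ for each of its pairs.
\end{lemma}
\begin{proof}
Consider the row of $a$. If $\mu(a)>K\Delta$, it is empty by the column bound in $(I_{k-1})$. Otherwise run Dijkstra's algorithm from $a$ on the arcs of tier at most $j_k$, up to cost $r_k$, with fixed tie-breaking. Do not expand a vertex $v\neq a$ reached at cost $d$ if $\est_{k-1}(a,v)\le d+e_{k-1}$. Every expanded $v\ne a$ lies in the row of $a$ in $U_{k-1}$, which gives the time bound.

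Report each $b\ne a$ reached at a cost $d$ with $\est_k(a,b)>d+e_k$. Every reported pair lies in $U_k$. Conversely, let $(a,b)\in U_k$ and let $Q$ attain $\dist_k(a,b)$. Then $\est_{k-1}(a,b)>\cost(Q)+E_k$. By $(B_{k-1})$, no prefix of $Q$ is $(k-1)$-covered. So every vertex of $Q$ is reached at its true distance and expanded, and $b$ is reported.
\end{proof}

\subsection{The thinning step}

We explain how to reduce the row masses to $\Delta$. Columns are treated afterwards in the same way. Represent each vertex $v$ by $\mu(v)$ tokens, so that $(a,b)$ counts as $\mu(a)\mu(b)$ pairs of tokens. Let $S$ initially contain all vertices, and repeat the following three operations.

\begin{enumerate}
\item \emph{Find the large rows.} Sample $O(M\log n/\Delta)$ tokens and list their columns. Use the resulting estimates to shrink $S$, so that w.h.p.\ it retains every vertex of row mass above $\Delta$ and only vertices of row mass at least $\Delta/2$. Let $s=\mu(S)$. If $s\le M/\Theta$, isolate the vertices of $S$ and stop. Otherwise let $U$ denote the current set of token pairs of $U_k$ whose first vertex is in $S$, and put
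\[
m=s\Delta/4,\qquad m^*=m^2/(sM)=s\Delta^2/(16M).
\]

\item \emph{Remove light bottlenecks.} Do the following for $i=1,\dots,q$, where $q=\Gamma\Lambda$. The \emph{route of index $i$} of a pair in $U$ is the path that Lemma~\ref{l:list} would return now. Perform $O(qKM\log n/\Delta)$ trials. A trial picks a uniform token of $S$ and a uniform integer in $[1,K\Delta]$, and takes the token with that rank in the row, if there is one. Then isolate all light vertices touched by the routes of the sampled pairs.

\item \emph{Select hubs.} A heavy vertex $y$ \emph{serves} $(a,b)$ if $d^-_{k,y}(a)+d^+_{k,y}(b)\le\dist_k(a,b)+e_k$. Examine the heavy vertices in turn. Select $y$ if it serves at least $m^*/\Gamma$ pairs of the current $U$, and do not select it if it serves fewer than $m^*/(2\Gamma)$. Either decision is allowed in between.
\end{enumerate}

The test in operation 3 is also done by sampling. If $\mu(y)>K\Delta$, then $(I_{k-1})$ implies that both balls equal $\{y\}$, so $y$ serves no pair of $U$. Otherwise each ball has mass at most $2K\Delta$. It then suffices to sample $O(K^2\Delta^2\Gamma\log n/m^*)=\poly(\Theta)$ token pairs from the two balls, and to test each using Lemma~\ref{l:list}. Hence every operation takes $M\poly(\Theta)$ time.

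\begin{lemma}
W.h.p., $|U|<m$ after operation 3.
\end{lemma}
\begin{proof}
A trial in operation 2 picks each pair of $U$ with probability at least $1/(sK\Delta)$. So w.h.p.\ every light vertex touched by more than $m^*/q$ routes of index $i$ is isolated at that point. No route of a later index touches it.

Suppose that $|U|\ge m$ after operation 3. Each remaining pair belonged to $U$ throughout, so it has $q$ routes. Distances only grow, so each route has cost at most the current value $d(a,b)=\dist_k(a,b)\le r_k$. Apply Theorem~\ref{t:hub} in $H_k$ with tier $j_k$, taking $A$ to be the tokens of $S$ and $B$ a copy of all tokens. We obtain a heavy vertex $y$ and at least $m^*/\Gamma$ pairs with walks through $y$. These walks have tier at most $j_{k-1}$ and cost at most $d(a,b)+10\eps\le r_{k-1}$.

Apply $(A_k)$ to such a walk. Its second alternative would give $\est_k(a,b)\le d(a,b)+e_k$, contrary to $(a,b)\in U_k$. So $y$ serves all these pairs. They were in $U$ when $y$ was examined, and distances do not change during operation 3. Hence $y$ was selected. But selecting $y$ removes from $U$ every pair it serves, a contradiction.
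\end{proof}

Thus $\mu(S)$ halves in each repetition. After $O(\log n)$ repetitions we stop, and all rows have mass at most $\Delta$. Together with the same procedure for columns, this proves $(I_k)$.

\paragraph{Completing the proof of Lemma~\ref{l:avg}.}
The total time is $M\poly(\Theta)=M\poly(h\Lambda)\gamma$.

In one repetition, $U$ starts with at most $sK\Delta$ pairs, and each selection removes at least $m^*/(2\Gamma)$ of them. So at most $32\Gamma KM/\Delta$ hubs are selected. The two balls of each have total mass at most $4K\Delta$. In round $R$, all the balls together have mass at most $2M(K+1)$. The sum in (i) is therefore $O(R\Gamma K^2M\log n)\le\gamma M$.

A ball of a heavy vertex $y$ has total degree at most $\deg(y)+K\Delta\le(1+K\Theta)\deg(y)$, which gives (iii). Each block is used by at most $R\Theta^2$ recorded walks, which gives (iv).

It remains to count the blocks deleted in one round. At most $2MK\Theta$ nonempty walks are recorded, so at most $4MK\Lambda/\Theta$ blocks reach the limit $\Theta^2$. The vertices lying in too many balls have mass at most $2MK/\Theta$. The two final sets $S$ have mass at most $2M/\Theta$. One execution of operation 2 deletes at most
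\[
q\cdot O(qKM\log n/\Delta)\cdot2\Lambda g\cdot\Delta/\Theta
\]
blocks. Over all rounds, the total is $O(R\Gamma^2\Lambda^3Kg\log^2n)\cdot M/\Theta\le M/h$. This completes the proofs of Lemma~\ref{l:avg} and Theorem~\ref{t:cover}.

\section{Proof of Theorem~\ref{t:hub}}\label{s:hub}

We find two routes $P$ and $P'$ that are both crossed by many other routes. A pair $(a,b)$ will travel from $a$ to $P$, along $P$, across to $P'$, along $P'$, and on to $b$. The hub is found in the connector where this walk leaves $P$. Throughout, $\Gamma$ is a sufficiently large fixed power of $g\eps^{-1}\log n$.

\subsection{Dense sets of routes}

Keep at least $\eps m/3$ pairs whose budgets lie in one interval of length $\eps$. Repeatedly discard tokens of $A$ lying in fewer than $\eps m/(12|A|)$ pairs and tokens of $B$ lying in fewer than $\eps m/(12|B|)$ pairs. At most $\eps m/6$ pairs are lost, so some remain.

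View the routes of the remaining pairs as the edges of a bipartite multigraph on the tokens, with $q$ parallel edges for each pair. Let $\vol(x)$ be the degree of $x$ in this multigraph, and let the volume of a set of tokens be the sum of their degrees. For all remaining $a\in A$ and $b\in B$,
\begin{equation}\label{e:vol}
\vol(a)\vol(b)\ge q^2\eps^2m^*/144.
\end{equation}

A nonempty set $F$ of routes is \emph{$\beta$-dense} if $|F|$ is at least $\beta$ times the volume of the tokens incident to $F$. It is \emph{$\beta$-full} if every such token $x$ is incident to at least $\beta\vol(x)$ routes of $F$.

\begin{lemma}\label{l:dense}
Let $0<\beta\le1$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Every $\beta$-dense set has a $\beta$-full subset.
\item A $\beta$-full set contains routes of at least $\beta^2\eps^2m^*/144$ distinct pairs.
\item Let $F$ be $\beta$-full. For each incident $a\in A$, let $\mathcal E_a$ be a set of at least $\beta\vol(a)/4$ routes at $a$. Fix an incident $b\in B$ and a light vertex $z$. Choose a uniform route of $F$ at $b$, let $a$ be its other end, and choose a uniform route of $\mathcal E_a$. The latter route touches $z$ with probability at most $580/(\beta^2\eps^2q)$.
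\end{enumerate}
\end{lemma}
\begin{proof}
For (a), repeatedly remove a token $x$ incident to fewer than $\beta\vol(x)$ routes. Fewer than $|F|$ routes are removed in total.

For (b), an incident token $b$ has at least $\beta\vol(b)/q$ neighbors. Each neighbor $a$ lies in at least $\beta\vol(a)/q$ pairs. Now apply~\eqref{e:vol}.

For (c), exactly $\vol(a)/q$ routes at $a$ have any given index. So a route whose index is the exceptional one for $z$ is chosen with probability at most $4/(\beta q)$. At most $m^*$ other routes touch $z$. Each is chosen with probability at most
\[
\frac{q}{\beta\vol(b)}\cdot\frac4{\beta\vol(a)}\le\frac{576}{\beta^2\eps^2qm^*}.\qedhere
\]
\end{proof}

\subsection{Two routes crossed by many others}

Let $\nu$ be the total volume and put $\phi=1/(4\log_2\nu)=\Omega(1/\log n)$. Start with the set of all tokens. Repeatedly split a set into two parts if the number of routes between them is less than $\phi$ times the smaller of their volumes. A token is on the smaller side at most $\log_2\nu$ times, so at most $\nu/4$ of the $\nu/2$ routes are cut. Hence some final part $Y$ spans a set $F$ of at least $\vol(Y)/4$ routes.

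The multigraph $(Y,F)$ is connected and has conductance at least $\phi$. For $x\in Y$ we have $\vol(Y\setminus\{x\})\ge|F|\ge\vol(x)/4$. The cut around $x$ therefore shows that $F$ is $\phi/4$-full.

By Lemma~\ref{l:cross}, an $\Omega(\log^{-4}n)$ fraction of the ordered pairs $(V,P)\in F^2$ have intersecting traces. For each such pair fix a \emph{meeting}, that is, a point of $V$ and a point of $P$ at the same vertex of $\Gh$.

The \emph{position} of a point is the cost of the preceding arcs, plus $1/D$ times the length of the preceding part of the current arc's trace. By~\eqref{e:cost}, positions are nondecreasing along a route and lie in $[0,2]$. The \emph{type} of a meeting is the ordered pair of its two positions, each rounded down to a multiple of $\eps$. Say that $V$ \emph{meets} $P$ if their meeting has the most frequent type. This holds for a fraction $\sigma=\Omega(\eps^2/\log^4n)$ of $F^2$.

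By convexity, $V$ meets both $P$ and $P'$ for at least a $\sigma^2$ fraction of the triples $(V,P,P')\in F^3$. By symmetry, in at least a $\sigma^2/2$ fraction the meeting with $P$ also comes no later on $V$ than the meeting with $P'$.

Apply Lemma~\ref{l:dense}(c) to $F$, with $\mathcal E_a$ consisting of all routes of $F$ at $a$, and choose $b$ in proportion to its degree in $F$. The resulting route is uniform in $F$. So a uniform route touches a given light vertex with probability $O(\log^2n/(\eps^2q))$. A fixed route $P$ touches at most $2\Lambda g$ vertices. Hence the fraction of triples in which $P$ touches a light vertex also touched by $V$ or $P'$ is $O(g\log^2n/(\eps^2\Gamma))\le\sigma^2/4$.

By averaging, we can fix $P$ and $P'$ for which at least $\sigma^2|F|/4$ routes $V$ satisfy the following.
\begin{itemize}
\item[$(\dagger)$] $V$ meets $P$ and $P'$, in this order along $V$. No light vertex touched by $P$ is touched by $V$ or by $P'$.
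\end{itemize}
These routes form a $\beta$-dense set for $\beta=\sigma^2/16$. Let $\cV$ be a $\beta$-full subset.

\subsection{Rerouting through few hubs}

For $V\in\cV$, let $x(V)$ and $x'(V)$ be the points of $P$ and $P'$ in its two meetings. We use a quantile version of the familiar first and last vertices on a path~\cite{Sub93,Tho04}.

For a token $a\in A$ incident to $\cV$, let $\mathcal E_a$ be the quarter, rounded up, of its routes in $\cV$ with the earliest $x(V)$. Let $f(a)$ be the latest value of $x$ on $\mathcal E_a$. For an incident $b\in B$, let $\mathcal E_b$ be the quarter, rounded up, with the latest $x'(V)$. Let $f(b)$ be the earliest value of $x'$ on $\mathcal E_b$. A route $V\in\cV$ from $a$ to $b$ is \emph{good} if $f(a)\preceq x(V)$ and $x'(V)\preceq f(b)$. Each condition fails for less than a quarter of $\cV$, so at least half of $\cV$ is good.

Choose routes $V_1,\dots,V_r\in\cV$, one for each Pareto-optimal value of $(x,x')$, where later $x$ and earlier $x'$ are preferred. Order them so that both $x$ and $x'$ increase. For a good route from $a$ to $b$, the indices $i$ satisfying
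\begin{equation}\label{e:order}
f(a)\preceq x(V_i)\qquad\text{and}\qquad x'(V_i)\preceq f(b)
\end{equation}
form a nonempty interval. Its left end depends only on $a$, and its right end only on $b$. Assign to the route the index in this interval divisible by the largest power of two. This index is obtained by rounding the left end up, and also by rounding the right end down, to a multiple of that power. So the set $I_x$ of indices assigned to the good routes at any token $x$ has size $O(\log n)$.

For each incident token $x$, choose $R_x\in\mathcal E_x$ uniformly and independently. Consider a good route from $a$ to $b$ with assigned index $i$. By~\eqref{e:order} and $(\dagger)$, we can form a splice of
\[
R_a,\quad P,\quad V_i,\quad P',\quad R_b
\]
that switches at the fixed meetings. Fact~\ref{f:splice} turns it into an $a\to b$ walk $Q$ of tier at most $j+1$.

\begin{lemma}
$\cost(Q)\le d(a,b)+10\eps$.
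\end{lemma}
\begin{proof}
All four meetings have the same type. So for some $\theta$, their positions on $R_a$, $V_i$ and $R_b$ lie in $[\theta,\theta+\eps)$. Their positions on $P$ and $P'$ also lie in an interval of length $\eps$.

Count each whole arc of the splice at its cost, and each part containing a switch at $1/D$ times its length. By~\eqref{e:cost}, $R_a$ contributes at most $\theta+\eps$. Each of $P$, $V_i$ and $P'$ contributes at most $\eps$. Finally, $R_b$ contributes at most $\cost(R_b)-\theta$. The budgets differ by at most $\eps$, so the total is at most $d(a,b)+5\eps$.

There are at most four connectors, each with at most $5g$ arcs. Using~\eqref{e:cost} again,
\[
\cost(Q)\le(1+\eps)(d(a,b)+5\eps)+20g\cdot\frac{\eps}{20g}\le d(a,b)+10\eps.\qedhere
\]
\end{proof}

Let $Z_a$ consist of the vertices of the following blocks: the block of $R_a$ at its meeting with $P$, and the blocks of $P$ at $x(V_i)$ for $i\in I_a$. Let $Z_b$ consist of the vertices of the following blocks: the block of $R_b$ at its meeting with $P'$, and, for $i\in I_b$, the block of $V_i$ at its meeting with $P$ and the block of $P'$ at $x'(V_i)$. Both sets have $O(g\log n)$ vertices.

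Look at the connector of $Q$ that replaces the switch from $P$ to $V_i$. It starts in $Z_a$ and ends in $Z_b$. Each of its arcs has both ends in $Z_a$ or both ends in $Z_b$. Its first vertex in $Z_b$ therefore lies in $Z_a\cap Z_b$. Call this vertex the \emph{hub} of the good route.

Suppose that the hub is light. It lies in $Z_b$, so it is touched by $P'$ or by a route of $\cV$. By $(\dagger)$, it is not touched by $P$. Since it also lies in $Z_a$, it is touched by $R_a$. Thus a light hub forces $R_a$ to touch a light vertex of $Z_b$.

Fix $b$ and $R_b$, which determines $Z_b$. By Lemma~\ref{l:dense}(c), the expected fraction of the routes of $\cV$ at $b$ for which this happens is at most $|Z_b|\cdot580/(\beta^2\eps^2q)\le1/4$. We can therefore fix all the $R_x$ so that at least $|\cV|/4$ good routes have a hub that is not light.

Group these routes by their hubs. Since $\cV$ is $\beta$-full, their number is at least $\beta/8$ times the volume of the tokens incident to $\cV$. Each token $x$ is incident to at most $|Z_x|=O(g\log n)$ groups. Hence some group is $\beta'$-dense for $\beta'=\Omega(\beta/(g\log n))$. By parts (a) and (b) of Lemma~\ref{l:dense}, it contains routes of at least $\beta'^2\eps^2m^*/144\ge m^*/\Gamma$ distinct pairs. Its hub is the required vertex $y$. This proves Theorem~\ref{t:hub}, and with it Theorem~\ref{t:main}.

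{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}
\bibitem{ACG12} I.~Abraham, S.~Chechik, and C.~Gavoille. Fully dynamic approximate distance oracles for planar graphs via forbidden-set distance labels. STOC 2012.
\bibitem{AIY13} T.~Akiba, Y.~Iwata, and Y.~Yoshida. Fast exact shortest-path distance queries on large networks by pruned landmark labeling. SIGMOD 2013.
\bibitem{BLR10} P.~Biswal, J.~R. Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM}, 2010.
\bibitem{BCGMW25} I.~Boneh, S.~Chechik, S.~Golan, S.~Mozes, and O.~Weimann. \~Optimal fault-tolerant labeling for reachability and approximate distances in directed planar graphs. arXiv:2503.18474, 2025.
\bibitem{CKT22} H.-C. Chang, R.~Krauthgamer, and Z.~Tan. Almost-linear $\eps$-emulators for planar graphs. STOC 2022.
\bibitem{CMT19} P.~Charalampopoulos, S.~Mozes, and B.~Tebeka. Exact distance oracles for planar graphs with failing vertices. SODA 2019.
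\bibitem{CGHPS20} L.~Chen, G.~Goranci, M.~Henzinger, R.~Peng, and T.~Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020.
\bibitem{CHKZ03} E.~Cohen, E.~Halperin, H.~Kaplan, and U.~Zwick. Reachability and distance queries via 2-hop labels. \emph{SIAM J. Comput.}, 2003.
\bibitem{DPW22} D.~Das, M.~Probst Gutenberg, and C.~Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. SODA 2022.
\bibitem{DS07} K.~Diks and P.~Sankowski. Dynamic plane transitive closure. ESA 2007.
\bibitem{FR06} J.~Fakcharoenphol and S.~Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. \emph{J. Comput. Syst. Sci.}, 2006.
\bibitem{FGPP24} A.~Filtser, G.~Goranci, N.~Patel, and M.~Probst Gutenberg. Near-optimal $(1+\eps)$-approximate fully-dynamic all-pairs shortest paths in planar graphs. FOCS 2024.
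\bibitem{FGNS23} S.~Forster, G.~Goranci, Y.~Nazari, and A.~Skarlatos. Bootstrapping dynamic distance oracles. ESA 2023.
\bibitem{HRT15} J.~Holm, E.~Rotenberg, and M.~Thorup. Planar reachability in linear space and constant time. FOCS 2015.
\bibitem{IKP21} G.~F. Italiano, A.~Karczmarz, and N.~Parotsidis. Planar reachability under single vertex or edge failures. SODA 2021. arXiv:2101.02574.
\bibitem{KW26} A.~Karczmarz and M.~W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.
\bibitem{Kle05} P.~N. Klein. Multiple-source shortest paths in planar graphs. SODA 2005.
\bibitem{KL24} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. SODA 2024.
\bibitem{LR99} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 1999.
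\bibitem{Mat14} J.~Matou\v{s}ek. Near-optimal separators in string graphs. \emph{Combin. Probab. Comput.}, 2014.
\bibitem{Rac08} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
\bibitem{Sub93} S.~Subramanian. A fully dynamic data structure for reachability in planar digraphs. ESA 1993.
\bibitem{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 2004.
\bibitem{UY91} J.~D. Ullman and M.~Yannakakis. High-probability parallel transitive-closure algorithms. \emph{SIAM J. Comput.}, 1991.
\bibitem{Wlo26} M.~W{\l}odarczyk. Polylogarithmic shortest path decompositions for minor-free graphs in near-linear time. arXiv:2612.36862, 2026.
\end{thebibliography}
}
\end{document}
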